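# Occupation-time percolation for random interlacements is sharp

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the sites of $\mathbb Z^d$, $d\ge3$, where the occupation time of random interlacements lies above, or below, a given cut-off. We show that both sets have a sharp phase transition in the intensity, for every cut-off. It follows that the critical curves introduced by Rodriguez coincide. This was known only for cut-off zero, that is, for the vacant set.

The proof rests on a coupling. In a box of size $n$, the interlacements dominate, and are dominated by, a Poisson cloud of walks of length $(\log n)^C$ with almost the same density.

We also prove sharpness for the two-sided level sets of the Gaussian free field, and for the level sets of any Lipschitz local function of it.

## 1. Main results

### 1.1. The phase transitions of occupation times are sharp

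Let $d\geq3$. For a finite set $K\subseteq\mathbb Z^d$ and $x\in K$, let $e_K(x)$ be the probability that simple random walk started at $x$ never returns to $K$. Random interlacements at intensity $u>0$ [Szn10] form a Poisson cloud of bi-infinite trajectories. Those which visit $K$, followed from their first visit, are independent simple random walks whose starting points form a Poisson process of intensity $ue_K$. Each visit lasts an independent exponential time of mean one. Let $L_u(x)$ be the total time spent at $x$ and, for $\alpha\ge0$, set
$$\mathcal I^{u,\alpha}=\{x: L_u(x)>\alpha\},\qquad \mathcal V^{u,\alpha}=\{x: L_u(x)\le\alpha\}.$$

Percolation of these sets was introduced by Rodriguez [Rod14], who defined
$$u_*(\alpha)=\inf\{u:\mathcal V^{u,\alpha}\text{ does not percolate}\},\qquad \alpha_*(u)=\inf\{\alpha:\mathcal I^{u,\alpha}\text{ does not percolate}\}.$$
The thresholds $u_{**}(\alpha)$ and $\alpha_{**}(u)$ are obtained by asking instead for stretched exponential decay of connection probabilities. The following is known.

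- [Rod14]: the functions $u_*$ and $\alpha_*$ are positive and non-decreasing, and $u_{**}$ and $\alpha_{**}$ are finite.
- [DGRST23a], together with [DGRST23b, DGRST23c]: $u_*(0)=u_{**}(0)$.

Whether the lines $u_*(\cdot)$ and $u_{**}(\cdot)$, and the lines $\alpha_*(\cdot)$ and $\alpha_{**}(\cdot)$, coincide is stated as an open problem in [Rod14, Figure 1]. Our main result is the following, where $\partial B_n=\{x:|x|_\infty=n\}$.

**Theorem 1.1.** *Let $d\ge3$, $\alpha\ge0$ and $u>0$.*

*(i) If $\mathcal V^{u,\alpha}$ has a.s. no infinite component, then for every $v>u$ there exists $c>0$ such that, for all large $n$,*
$$\mathbb P[0\leftrightarrow\partial B_n\text{ in }\mathcal V^{v,\alpha}]\le \exp(-n^c).$$

*(ii) If $\mathcal I^{u,\alpha}$ has a.s. no infinite component, then such a bound holds for $\mathcal I^{v,\alpha}$, for every $0<v<u$.*

*In particular, $u_{**}(\alpha)=u_*(\alpha)$ for every $\alpha\geq 0$, and $\alpha_*(u)\le\alpha_{**}(u)\le\lim_{v\downarrow u}\alpha_*(v)$ for every $u>0$.*

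**Remark 1.2.** The two pairs of critical lines thus coincide as curves in the $(u,\alpha)$-plane. We do not prove that $\alpha_*$ is continuous, so the pointwise identity $\alpha_{**}(u)=\alpha_*(u)$ is obtained for all but at most countably many $u$. The case $\alpha=0$ of (i) is due to [DGRST23a]; we do not use it. That work also proves local uniqueness in the supercritical phase, which we do not address.

### 1.2. Two-sided level sets of the Gaussian free field

The third model of [Rod14] is $\{|\varphi|\ge h\}$, where $\varphi$ is the Gaussian free field on $\mathbb Z^d$. This is the centered Gaussian field whose covariance is the Green function $g$ of simple random walk. The situation is as follows.

- Theorem 4.7 of [Rod14]: connection probabilities in $\{|\varphi|\ge h\}$ have stretched exponential decay for large $h$.
- [DGRS23] and Theorem 1.2 of [Mui24]: the transition of the one-sided sets $\{\varphi\ge h\}$ is sharp.

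**Theorem 1.3.** *Let $\varphi$ be a finite vector of independent Gaussian free fields on $\mathbb Z^d$, $d\ge3$. Let $F$ be a Lipschitz function of finitely many values of $\varphi$, and let $\Psi(x)=F(\varphi(x+\cdot))$. If $\{\Psi\le t'\}$ has a.s. no infinite component, then for every $t<t'$ there exists $c>0$ such that, for all large $n$,*
$$\mathbb P[0\leftrightarrow\partial B_n\text{ in }\{\Psi\le t\}]\le\exp(-n^c).$$

This covers $\{|\varphi|\ge h\}$ and $\{|\varphi|\le h\}$. The proof, in Section 4, follows the scheme of [Mui24]. The only new ingredient is a bound on influences which requires no monotonicity.

### 1.3. Splicing versus interpolation

Fix $\alpha$. To treat both sets at once, we call *open* the sites of $\mathcal I^{t,\alpha}$ when $t>0$, and those of $\mathcal V^{-t,\alpha}$ when $t<0$. We write $\mathbb P_t$ for the law of the open set. This set increases with $t$ on each half-line.

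A *piece* of length $T$ is a nearest-neighbour path $w(0),\dots,w(T-1)$ with a holding time at each index. Let $\mu_T$ be the sum over $x\in\mathbb Z^d$ of the laws of the random walk pieces started at $x$. The *cloud* $\Pi_t$ is a Poisson process of intensity $|t|T^{-1}\mu_T$. Its occupation times define an open set $\omega_t$ by the same rule as above. We write $\mathbb P_t^T$ for the law of $\omega_t$.

**Proposition 1.4.** *Let $J\subseteq\mathbb R\setminus\{0\}$ be compact. There exists $c>0$ such that, for $T$ large, $t\in J$, $n\ge T$ and every increasing event $A$ depending on the sites of $B_n$,*
$$\mathbb P^T_{t-T^{-1/25}}[A]-n^de^{-T^c}\le\mathbb P_t[A]\le\mathbb P^T_{t+T^{-1/25}}[A]+n^de^{-T^c}.$$

Such clouds are central in [DGRST23a, DGRST23b], where one interpolates between lengths $T$ and $2T$. The delicate direction is to cover long trajectories by independent short ones, and there the junctions are hidden in suitable obstacles. We instead splice two pieces at one of their intersection points, so that no gap has to be filled. The soft local times of Popov and Teixeira [PT15] allow us to do this while keeping the exact law of the walk. We then build an infinite cluster scale by scale, with a new cloud at each scale.

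Several steps adapt known ideas.

- The algorithm in Step 3 below is that of [DRT19].
- The reflection argument and the use of a two-arm bound to join scales are as in [Cer15, CMT24].
- The merging of clusters in Step 5 comes from [BT17].
- The distinction according to the cost of a disconnection comes from [DGRS23].
- The domination of a small noise by a change of parameter is used for sharp thresholds in [GV20].

### 1.4. The main tools: three inequalities on product spaces

Let $x=(x_i)$ be a finite family of independent variables and let $f(x)\in\{0,1\}$. Let $\mathrm{Inf}_i(f)$ be the probability that $f$ changes when $x_i$ is resampled, and let $I(f)=\sum_i\mathrm{Inf}_i(f)$.

**Theorem 1.5** ([OSSS05]; see [DRT19] for general spaces). *If a randomized algorithm determines $f$ and reads $x_i$ with probability $\delta_i$, then $\mathrm{Var}[f]\le\sum_i\delta_i\,\mathrm{Inf}_i(f)$.*

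**Theorem 1.6** (Bourgain [Bou99]; this form follows from [OD14, Theorem 10.47]). *There is a universal constant $C$ such that, for i.i.d. variables and every $k\ge1$,*
$$\mathrm{Var}[f]\le \frac{C\,I(f)}{k}+e^{Ck^2}\,\mathbb E\Big[\max_{|Z|\le k}\big|\mathbb E[f\mid (x_i)_{i\in Z}]-\mathbb E[f]\big|\Big].$$

**Theorem 1.7** (Reverse hypercontractivity [MOS13]). *Let $y$ be obtained from $x$ by resampling each coordinate independently with probability $\eta$. Then, for all events $A,B$ with $\mathbb P[x\in B]>0$,*
$$\mathbb P[y\in A\mid x\in B]\ge\big(\mathbb P[x\in A]\,\mathbb P[x\in B]\big)^{2/\eta}.$$

More precisely, [MOS13] shows that the noise operator $\mathsf T$ satisfies $\|\mathsf Th\|_q\ge\|h\|_p$ for $h>0$, whenever $q<p<1$ and $1-\eta\le(1-p)/(1-q)$. Theorem 1.7 is the case $p=-q=\eta/2$ combined with the reverse Hölder inequality. Theorems 1.6 and 1.7 extend from finite spaces to arbitrary ones by approximation in $L^1$.

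For the cloud, the variable indexed by $z\in\mathbb Z^d$ is the set of pieces starting at $z$. It affects only the sites of $B_T(z)$. The Poincaré inequality and Russo's formula for Poisson processes [LP17, Chapters 18 and 19] give, for every increasing event $A$ depending on finitely many sites,
$$I(1_A)\le2|t|\,\frac{d}{dt}\mathbb P^T_t[A].\tag{1.1}$$

**Notations.** Distances are in the supremum norm. We write $B_n(x)$ and $\partial B_n(x)$ for the ball and the sphere of radius $n$ around $x$, and omit $x$ when it is $0$. We write $U\leftrightarrow V$ if a nearest-neighbour path of open sites meets $U$ and $V$, and we let $\pi_n(t)=\mathbb P_t[0\leftrightarrow\partial B_n]$. Constants $c,C>0$ may depend on $d$, $\alpha$ and the fixed parameters $t_i$, but never on a scale.

## 2. Proof of sharpness

In this section we deduce Theorem 1.1 from Proposition 1.4. The main part is the following statement.

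**Proposition 2.1.** *If $\pi_n(t_0)\ge n^{-d}$ for all large $n$, then for every $t>t_0$ of the same sign as $t_0$ there is an infinite cluster with positive $\mathbb P_t$-probability.*

**Step 1. Proposition 2.1 implies Theorem 1.1.** Let $t<t_0<t'$ have the same sign, and assume that there is no percolation at $t'$. Let $p_m(s)=\mathbb P_s[B_m\leftrightarrow\partial B_{2m}]$. Since $p_m\le|\partial B_m|\pi_m$, Proposition 2.1 gives $\liminf_m p_m(t_0)=0$.

In the cloud with $T=m$, the events $\{B_m(z)\leftrightarrow\partial B_{2m}(z)\}$ are independent for points $z$ at mutual distances larger than $6m$. By a Peierls argument, there is $c_0=c_0(d)$ with the following property. If these events have probability at most $c_0$, then $B_n\leftrightarrow\partial B_{2n}$ has probability at most $Cn^de^{-cn/m}$ for all $n\geq m$.

Suppose that $m$ is large, $s\in[t,t_0]$ and $p_m(s)\le c_0/2$. Applying Proposition 1.4 twice, we get
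$$p_n(s-2m^{-1/25})\le Cn^d\big(e^{-cn/m}+e^{-m^c}\big)\le\exp(-n^{c'})\qquad\text{for }m^2\le n\le m^4 .$$
In particular, the assumption holds again at scale $m^2$ and parameter $s-2m^{-1/25}$. Start from $s=t_0$ and a suitable large $m$, and iterate along $m,m^2,m^4,\dots$ The total change of parameter is less than $t_0-t$. Hence $p_n(t)\le\exp(-n^{c'})$ for all large $n$, which proves (i) and (ii).

In the remaining steps we prove Proposition 2.1. Fix $t_0<t_1<\dots<t_5$ with $t_5-t_0<|t_0|/2$. It is enough to prove percolation at $t_5$. For a large real number $\lambda$, set
$$T=\lceil\lambda^\kappa\rceil,\quad R=\lceil e^{\log^2\lambda}\rceil,\quad\rho=2\lceil e^{\lambda^{1/4}}\rceil,\quad M=\lceil e^{\sqrt\lambda}\rceil,\quad N=\lceil e^\lambda\rceil,\quad\delta=\lambda^{-1/10}.$$
We fix $\kappa\geq3$ so large that Proposition 1.4 gives, for increasing events in $B_{N^2}$ and $t\in[t_0,t_5]$,
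$$\mathbb P^T_{t-\delta}[A]-e^{-\lambda^2}\le\mathbb P_t[A]\le\mathbb P^T_{t+\delta}[A]+e^{-\lambda^2}.\tag{2.1}$$
All parameters below lie in $[t_0,t_5]$.

**Step 2. Sprinkling joins two points at polynomial cost.** We first claim that
$$\mathbb P^T_t[x\leftrightarrow y\text{ in }B_{2r}]\ge r^{-C}\qquad\text{for }t\ge t_1,\ 2\le r\le N,\ x,y\in B_r.\tag{2.2}$$
For each $m\ge1$, some $z\in\partial B_m$ satisfies $\mathbb P_{t_0}[0\leftrightarrow z\text{ in }B_m]\ge cm^{-2d}$. By symmetry, we may assume that $z\cdot e=m$ for any prescribed unit vector $e\in\mathbb Z^d$. Reflect in the hyperplane $\{x\cdot e=m\}$ and use the FKG inequality. This shows that $0$ is connected to $2me$ in $B_m\cup B_m(2me)$ with probability at least $cm^{-4d}$. One can go from $x$ to $y$ by at most $d$ such moves and $d$ unit steps, with all intermediate points in $B_r$. Now FKG and (2.1) give (2.2).

We couple the clouds $\Pi_t$ monotonically. Passing from one parameter to another then amounts either to adding an independent cloud or to deleting pieces independently. We call both operations *sprinkling*. Given $\Pi_t$, sprinkling acts independently at different starting points and satisfies FKG.

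**Lemma 2.2.** *Let $A$ be an increasing event depending on finitely many sites. Let $0<\eta<|t|$ and $0<\beta<1$. With probability at least $1-\beta$,*
$$\mathbb P[\omega_{t+\eta}\in A\mid\Pi_t]\ge\big(\beta\,\mathbb P^T_t[A]\big)^{2|t|/\eta}.$$
*The same holds for a decreasing event, with $\omega_{t-\eta}$ in place of $\omega_{t+\eta}$.*

*Proof.* Only a set of pieces of finite measure matters. Let $\Pi'$ be obtained from $\Pi_t$ by deleting each piece with probability $\eta/|t|$ and adding an independent cloud of intensity $\eta T^{-1}\mu_T$.

Theorem 1.7 applies to $(\Pi_t,\Pi')$. Indeed, write $\Pi_t$ as the superposition of $m$ i.i.d. Poisson processes and resample each with probability $\eta/|t|$. The resulting pair converges to $(\Pi_t,\Pi')$ in total variation as $m\to\infty$.

The event $A$ is monotone in the cloud. If we perform only the favourable one of the two operations, deletion or addition, we obtain exactly the sprinkling in the statement. So the left-hand side is at least $\mathbb P[\Pi'\text{ realizes }A\mid\Pi_t]$. Let $B$ be the event that the claimed inequality fails. If $\mathbb P[B]>0$, then
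$$(\beta\,\mathbb P^T_t[A])^{2|t|/\eta}>\mathbb P[\Pi'\text{ realizes }A\mid B]\ge(\mathbb P[B]\,\mathbb P^T_t[A])^{2|t|/\eta},$$
so $\mathbb P[B]<\beta$. ∎

Say that $B_r(z)$ is *$\gamma$-gluable* from $t$ to $t+\eta$ if, for all $x,y\in B_r(z)$,
$$\mathbb P[x\leftrightarrow y\text{ in }\omega_{t+\eta}\cap B_{2r}(z)\mid\Pi_t]\ge\gamma .$$
This depends only on the pieces of $\Pi_t$ starting in $B_{2r+T}(z)$. By (2.2), Lemma 2.2 and a union bound over $x,y$, we have for $t\ge t_1$ and $2\le r\le N$
$$\mathbb P\big[B_r(z)\text{ is not }(\beta/r)^{C/\eta}\text{-gluable}\big]\le\beta.\tag{2.3}$$

**Step 3. A small ball is connected far away with positive probability.** We show that, for some $\varepsilon_0>0$ independent of $\lambda$,
$$\mathbb P^T_{t_2}[B_{2T}\leftrightarrow\partial B_{2N}]\ge\varepsilon_0.\tag{2.4}$$

Let $a_n(t)=\mathbb P^T_t[B_{2T}\leftrightarrow\partial B_n]$ and let $n\ge m\ge2N$. To determine this event, choose $j$ uniformly in $\{2T,\dots,n\}$ and explore the clusters of $B_n$ which meet $\partial B_j$. To learn the state of a site $x$, read the variables indexed by $B_T(x)$.

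If the variable $z$ is read, then either $z$ is at distance less than $m$ from $\partial B_j$, or $B_{2T}(z)\leftrightarrow\partial B_m(z)$. Hence $\delta_z\le4m/n+a_m$. Theorem 1.5 and (1.1) give
$$a_n(1-a_n)\le C\,(m/n+a_m)\,a_n' .$$
Integrating, we see that the hypothesis of Lemma A.1 holds on $[t_1,t_2]$ with $\zeta=1$, $n_0=2N$ and a constant independent of $\lambda$.

Let $\varepsilon_0$ be given by that lemma. If (2.4) failed, we would have $a_{N^2}(t_1)\le\exp(-cN^{1/8})$. But $a_{N^2}(t_1)\ge N^{-2d}-e^{-\lambda^2}$ by (2.1), a contradiction for $\lambda$ large.

**Step 4. Two long paths are joined by sprinkling.** Let $t\ge t_1$. Let $U(z)$ be the event that any two paths of $\omega_t$ from $B_\rho(z)$ to $\partial B_M(z)$ are connected in $\omega_{t+\delta}$. We show that
$$\mathbb P[U(0)^c]\le2/\lambda.\tag{2.5}$$

By (2.3), $B_\rho(z)$ is $\gamma$-gluable from $t$ to $t+\delta$ with probability at least $1-1/\lambda$, where $\gamma=\exp(-\lambda^{2/5})$. Call a cluster of $\omega_t\cap B_{2M}$ *large* if it has at least $M/2$ sites. There are at most $CM^{d-1}$ large clusters.

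Go through the points $z\in10\rho\mathbb Z^d\cap B_M$ in a fixed order. At the turn of $z$, apply the sprinkling to the starting points in $B_{3\rho}(z)$. Call $z$ *active* if $B_\rho(z)$ is gluable and meets two large clusters which, just before its turn, are not connected in $B_{2M}$.

At an active point, two such clusters become connected with conditional probability at least $\gamma$. This can happen at most $CM^{d-1}$ times in total. So the expected number of active points is at most $CM^{d-1}/\gamma$.

If $U(z)$ fails and $B_\rho(z)$ is gluable, then $z$ is active. There are at least $c(M/\rho)^d$ points $z$, so translation invariance gives
$$\mathbb P[U(0)^c]\le\frac1\lambda+\frac{C\rho^d}{\gamma M}\le\frac2\lambda .$$

**Step 5. From positive probability to high probability.** We show that
$$\mathbb P^T_{t_4}[B_\rho\leftrightarrow\partial B_N]\ge1-C(\log\lambda)^{-1/3}.\tag{2.6}$$

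*Case 1: $\mathbb P^T_{t_3}[B_T\not\leftrightarrow\partial B_R]\ge R^{-d-1}$.* Set
$$k=\lfloor(\log\lambda)^{1/3}\rfloor,\quad s=\lfloor\sqrt\rho\rfloor,\quad\beta=1/\lambda,\quad\gamma=\exp(-\lambda^{1/6}),\quad q=\lfloor(t_3-t_2)/\delta\rfloor .$$
For $0\le j\le q$, let
$$\tau_j=t_2+j\delta,\qquad A_j=\{B_{\rho/2+js}\leftrightarrow\partial B_{2N-js}\},\qquad F_j=\mathbb P^T_{\tau_j}[A_j].$$
By (2.4), $\varepsilon_0\le F_0\le\dots\le F_q$. Since $qs\le\rho/2$, it is enough to bound $1-F_q$. For $x\in B_s$, the translate $x+A_j$ satisfies $A_{j-1}\subseteq x+A_j\subseteq A_{j+1}$.

Fix $1\le j\le q-2$, a parameter $t\in[\tau_j,\tau_{j+1}]$ and a set $Z$ of at most $k$ sites. Let $W=\bigcup_{z\in Z}B_T(z)$. Let $A^+$ (resp. $A^-$) be the event that $A_j$ holds when all sites of $W$ are declared open (resp. closed). We claim that
$$\mathbb P^T_t[A^+]\le F_{j+2}+(k+2)\beta,\qquad\mathbb P^T_t[A^-]\ge F_{j-1}-(k+2)\beta.\tag{2.7}$$

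Choose a maximal set $\mathcal X\subseteq B_s$ such that the sets $Z+x$, $x\in\mathcal X$, are at mutual distances larger than $4R$. Then $|\mathcal X|\ge|B_s|/(k^2|B_{4R}|)\ge s$.

For the first inequality, let $E_x$ be the event that $\omega_t\in x+A^+$ and that all the balls $B_T(z+x)$, $z\in Z$, are $\gamma$-gluable from $t$ to $t+\delta$. By (2.3), $\mathbb P[E_x]\ge\mathbb P^T_t[A^+]-k\beta$.

On $E_x$, follow a path realizing $x+A^+$. Each time it enters one of these balls, jump to its last visit to that ball. This selects at most $k$ pairs of points. If each pair is connected after sprinkling, then $\omega_{t+\delta}\in A_{j+1}$. By FKG, the sprinkling within distance $3T$ of $Z+x$ achieves this with conditional probability at least $\gamma^k$. Given $\Pi_t$, these attempts are independent for different $x\in\mathcal X$.

With probability at least $\mathbb P^T_t[A^+]-(k+1)\beta$, at least $\beta|\mathcal X|$ of the events $E_x$ occur. In that case all attempts fail with conditional probability at most $\exp(-\gamma^k\beta s)\le\beta$. Since $\mathbb P^T_{t+\delta}[A_{j+1}]\le F_{j+2}$, the first inequality follows.

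For the second inequality, call $B_T(y)$ *sealable* if
$$\mathbb P[B_T(y)\not\leftrightarrow\partial B_R(y)\text{ in }\omega_{t-\delta}\mid\Pi_t]\ge\gamma .$$
By Lemma 2.2 and the assumption of Case 1, this has probability at least $1-\beta$. Let now $E_x$ be the event that $\omega_t\notin x+A^-$ and that all the balls $B_T(z+x)$, $z\in Z$, are sealable.

On $E_x$, every open path realizing $A_{j-1}$ meets $W+x$, and such a path has diameter larger than $2R$. So $\omega_{t-\delta}\notin A_{j-1}$ as soon as all these balls are sealed. This has conditional probability at least $\gamma^k$, and depends only on the sprinkling within distance $R+T$ of $Z+x$. The same count as before gives $1-F_{j-1}\ge1-\mathbb P^T_t[A^-]-(k+2)\beta$. This proves (2.7).

The events $A^\pm$ do not depend on the variables indexed by $Z$. Thus the probability of $A_j$, whether conditioned on these variables or not, lies between $\mathbb P^T_t[A^-]$ and $\mathbb P^T_t[A^+]$. Theorem 1.6, (1.1) and (2.7) yield
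$$\varepsilon_0(1-F_q)\le\mathrm{Var}[1_{A_j}]\le\frac Ck\,\frac d{dt}\mathbb P^T_t[A_j]+e^{Ck^2}\big(F_{j+2}-F_{j-1}+2(k+2)\beta\big).$$
Integrate over $t\in[\tau_j,\tau_{j+1}]$; the integral of the derivative is at most $F_{j+1}-F_j$. Summing over $j$, we obtain
$$(q-2)\delta\,\varepsilon_0(1-F_q)\le\frac Ck+Ce^{Ck^2}(\delta+k\beta).$$
Since $(q-2)\delta\ge c$ and $e^{Ck^2}=\lambda^{o(1)}$, this gives (2.6).

*Case 2: $\mathbb P^T_{t_3}[B_T\not\leftrightarrow\partial B_R]<R^{-d-1}$.* Set $m=\lfloor R/10\rfloor$ and $h=T^2$. By (2.3), there is $\gamma=T^{-C}$ such that $B_{2T}(y)$ is $\gamma$-gluable from $t_3$ to $t_4$ with probability at least $1-T^{-3d}$. Call $y$ *bad* if it is not. Let $\mathcal G$ be the event that, for every $y\in B_{3m}$:

- (a) $B_T(y)\leftrightarrow\partial B_R(y)$ in $\omega_{t_3}$;
- (b) $B_h(y)$ does not contain $\lfloor T/20\rfloor$ bad points at mutual distances at least $20T$.

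Points at such distances are bad independently. Hence
$$\mathbb P[\mathcal G^c]\le|B_{3m}|\Big(R^{-d-1}+\big(|B_h|T^{-3d}\big)^{\lfloor T/20\rfloor}\Big)\longrightarrow0 .$$

Condition on $\Pi_{t_3}$ and assume $\mathcal G$. An *arm* is a cluster of $\omega_{t_3}\cap B_{4m}$ which meets $\partial B_{4m}$. By (a), every $B_T(y)$ with $y\in B_{3m}$ meets an arm.

Let $n=\lfloor m/(10h)\rfloor$ and $r_i=3m-10hi$ for $0\le i\le n$. At stage $i<n$, apply the sprinkling from $t_3$ to $t_4$ to the starting points in $B_{r_i}\setminus B_{r_{i+1}}$. Two arms are in the same *class* if they are currently connected in $B_{4m}$. After the stages $0,\dots,i-1$, let $X_i$ be the number of classes with an arm meeting $B_{r_i}$, and let $Y_i\le X_i$ be the number of classes with an arm meeting $B_{r_{i+1}}$.

Suppose that $Y_i\ge2$, and let $\mathcal K$ be one of these $Y_i$ classes. Call $y$ a *contact* if $B_{2T}(y)$ meets an arm in $\mathcal K$ and an arm not in $\mathcal K$. Any sphere in $B_{3m}$ which meets arms of both kinds contains a contact, because the sphere is connected and each of its points is within distance $T$ of an arm.

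So there is a contact $y\in\partial B_{r_i-5h}$. The two corresponding arms meet each of the spheres $\partial B_{20Tl}(y)$, $1\le l\le\lfloor T/20\rfloor$, and each of these spheres therefore contains a contact. By (b), one of these contacts $y'$ is not bad. Moreover $B_{5T}(y')\subseteq B_{r_i}\setminus B_{r_{i+1}}$. Hence, at stage $i$, the class $\mathcal K$ merges with another of the $X_i$ classes with conditional probability at least $\gamma$. It follows that, when $Y_i\ge2$,
$$\mathbb E[X_{i+1}\mid\text{past}]\le\min\big(Y_i,\ X_i-\gamma Y_i/2\big)\le\frac{X_i}{1+\gamma/2}.$$
When $Y_i\le1$ we have $X_{i+1}\le1$. Thus the expectation of $X_i1_{X_i\ge2}$ is divided by at least $1+\gamma/2$ at each stage, and on $\mathcal G$,
$$\mathbb P[X_n\ge2\mid\Pi_{t_3}]\le|B_{4m}|(1+\gamma/2)^{-n}.$$
This tends to $0$, since $R$ grows faster than any power of $T$.

Call $z\in m\mathbb Z^d$ *good* if $B_T(z)\leftrightarrow\partial B_R(z)$ in $\omega_{t_3}$, and all paths of $\omega_{t_3}\cap B_{4m}(z)$ from $B_{2m}(z)$ to $\partial B_{4m}(z)$ are connected in $\omega_{t_4}\cap B_{4m}(z)$. We have shown that $z$ is good with probability tending to $1$. On $m\mathbb Z^d$, goodness has a bounded range of dependence.

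The paths leaving $B_T(z)$ and $B_T(z')$, for two neighbouring good points, are connected in $\omega_{t_4}$. By [LSS97] and a Peierls argument, $\mathbb P^T_{t_4}[B_\rho\not\leftrightarrow\infty]\le Ce^{-c\rho/m}$. This gives (2.6).

**Step 6. Joining the scales.** Let $r\le\rho$ and $t\ge t_4$. Suppose that $B_r\leftrightarrow\partial B_M$ and $B_\rho\leftrightarrow\partial B_N$ in $\omega_{t+\delta}$, and that the event $U(0)$ of Step 4 holds at parameter $t+\delta$. Then $B_r\leftrightarrow\partial B_N$ in $\omega_{t+2\delta}$. By (2.1), (2.5) and (2.6),
$$\mathbb P_{t+3\delta}[B_r\leftrightarrow\partial B_N]\ge\mathbb P_t[B_r\leftrightarrow\partial B_M]-C(\log\lambda)^{-1/3}.\tag{2.8}$$
This inequality no longer involves the cloud.

Take $\lambda_i=\lambda_0^{2^i}$, so that $M(\lambda_{i+1})=N(\lambda_i)$, and let $r=\rho(\lambda_0)$. Use (2.6) and (2.1) at $\lambda_0$, and then (2.8) at $\lambda_1,\lambda_2,\dots$ If $\lambda_0$ is large, then $\sum_i3\lambda_i^{-1/10}\le t_5-t_4$ and
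$$\mathbb P_{t_5}[B_r\leftrightarrow\infty]\ge1-C\sum_{i\ge0}(2^i\log\lambda_0)^{-1/3}>0 .$$
This proves Proposition 2.1, and hence Theorem 1.1. ∎

## 3. Proof of Proposition 1.4

Let $u=|t|$ and $S=\lfloor T^{19/20}\rfloor$. We work with pieces of length $T_1\in\{T,T+2S\}$ and write $\mu=\mu_{T_1}$. The *core* of a piece consists of its indices $S,\dots,T_1-S-1$. Let $K=B_{n+10T}$, and let $\Gamma$ be the set of pieces starting in $B_{n+2T}$. Every piece which visits $B_n$ lies in $\Gamma$, and $\mu(\Gamma)\le Cn^d$.

**Step 1. Cutting a trajectory into pieces.** Let $X$ be one of the trajectories, started at its entrance in $K$. Take independent variables $a_i$, uniform in $\{0,\dots,S-1\}$, and $b_i$, uniform in $\{T_1-S,\dots,T_1-1\}$. Put $s_{i+1}=s_i+b_i-a_i$, where $s_0\leq T_1$ is an independent stationary delay. Each integer time is then one of the $s_i$ with probability $1/(T_1-S)$.

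Define the piece $w_i$ by
$$w_i(a_i+l)=X(s_i+l),\qquad0\le l\le b_i-a_i,$$
with the holding times of $X$ for $l<b_i-a_i$. Complete it in both directions with fresh steps and holding times. The walk does not reach $B_n$ before time $s_0$. So, on $B_n$, the occupation time of $X$ is at least that of the cores of the $w_i$, and at most that of the whole pieces.

Given $w_0,\dots,w_i$, the indices $b_i$ and $a_{i+1}$ are independent and uniform, and $w_{i+1}$ is a two-sided walk passing through $w_i(b_i)$ at index $a_{i+1}$. The restriction of $\mu$ to $\{w(a)=x\}$ is exactly the law of a two-sided walk passing through $x$ at index $a$. Hence $(w_i)$ is a Markov chain whose transition density with respect to $\mu$ is
$$\varrho(w',w)=\frac1{S^2}\sum_{b=T_1-S}^{T_1-1}n_w(w'(b)),\qquad\text{where }n_w(x)=\#\{a<S:w(a)=x\}.$$
The first piece also has a density with respect to $\mu$. It vanishes on $\Gamma$, since $w_0$ stays within distance $4T$ of the boundary of $K$.

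**Step 2. Soft local times.** Given the number of trajectories, list the pieces of all the chains in one sequence $z_1,z_2,\dots$, taking the chains in turn. Let $f_j$ be the conditional density of $z_j$ given the previous ones.

Let $\Xi$ be a Poisson process of pairs (piece, level) with intensity $\mu\otimes\mathrm{Leb}_{\mathbb R_+}$, independent of the number of trajectories. By [PT15, Section 4], one can construct from $\Xi$ the sequence $(z_j)$ and an independent sequence $(\xi_j)$ of i.i.d. exponential variables of mean one, with the following properties. Set $G_j=\sum_{l\le j}\xi_lf_l$. The points of $\Xi$ on or below the graph of $G_j$ are exactly the points $(z_l,G_l(z_l))$, $l\le j$. Given $(z_l,\xi_l)_{l\le j}$, the points above the graph form a Poisson process with the original intensity.

We then sample the trajectories from their conditional law given the pieces. Let $G=\lim_jG_j$ and
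$$v=\frac u{T_1-S},\qquad v_\pm=v\,(1\pm T^{-1/20}).$$

The expected number of unused points of $\Xi$ with piece in $\Gamma$ and level at most $v_-$ is $\int_\Gamma\mathbb E[(v_--G(w))_+]\,d\mu(w)$. The expected number of used points with piece in $\Gamma$ and level above $v_+$ is $\int_\Gamma\mathbb E[(G(w)-v_+)_+]\,d\mu(w)$. To see the latter, use the identity
$$f\;\mathbb P[a+\xi f>v_+]=\mathbb E\big[(a+\xi f-v_+)_+-(a-v_+)_+\big],\qquad a,f\ge0,$$
with $a=G_{j-1}(w)$ and $f=f_j(w)$, integrate over $\Gamma$ and sum over $j$. Therefore, outside an event of probability at most
$$\Delta=\int_\Gamma\mathbb E\Big[\big(|G(w)-v|-vT^{-1/20}\big)_+\Big]d\mu(w),$$
all points over $\Gamma$ of level at most $v_-$ are used, and none of level above $v_+$ is.

**Step 3. Concentration.** We show that $\Delta\le n^de^{-T^c}$. Fix $w\in\Gamma$. Then $G(w)$ is a compound Poisson variable with one summand $Y=\sum_{i\ge0}y_i$ per trajectory. Here $y_i=\xi_i'\varrho(w_i,w)$, and the $\xi_i'$ are independent exponential variables.

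Since $b_i$ is independent of $w_i$, we have $\mathbb E[y_i]=S^{-1}\mathbb E[n_w(X(s_{i+1}))]$. Each site receives on average $u$ visits from the interlacements, and $\sum_xn_w(x)=S$. Hence $\mathbb E[G(w)]=v$.

Let
$$H=\sup_x\sum_yg(x,y)\,n_w(y),\qquad\eta=H/S^2 .$$
Let $\mathcal F_i$ be generated by $s_0$, the walk up to time $s_i$, and $(w_j,a_j,b_j,\xi'_j)_{j<i}$. We have, for $l\ge1$,
$$\mathbb E[y_i^l\mid\mathcal F_i]\le(l!)^2\eta^{l-1}\,\mathbb E[y_i\mid\mathcal F_i],\qquad\sum_{j\ge i}\mathbb E[y_j\mid\mathcal F_i]\le\eta.\tag{3.1}$$

For the first bound, note that given $\mathcal F_i$ and $a_i$, the piece $w_i$ is a simple random walk from index $a_i$ on. Expand $\varrho(w_i,w)^l$, order the $l$ times and use the Markov property. The second factor $l!$ comes from $\xi_i'$.

For the second bound, the sum equals $S^{-1}\sum_{j>i}\mathbb E[n_w(X(s_j))\mid\mathcal F_i]$. A gap $s_{j+1}-s_j$ takes each value with probability at most $1/S$. Its values exceed $2S$ and lie in an interval of length less than $2S$. So any given time after $s_i$ is one of the $s_j$ with conditional probability at most $1/S$, independently of the walk. This proves (3.1).

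Expand $Y^k$ according to the distinct indices $i_1<\dots<i_r$ and their multiplicities $l_1,\dots,l_r$. Apply (3.1) successively, starting from the largest index. This gives
$$\mathbb E[Y^k]\le\sum_r\sum_{l_1+\dots+l_r=k}k!\,l_1!\cdots l_r!\;\eta^{k-1}\mathbb E[Y]\le2^k(k!)^2\eta^{k-1}\mathbb E[Y].$$
The $k$-th cumulant of $G(w)$ is thus at most $2^k(k!)^2\eta^{k-1}v$. A central moment is a sum of products of cumulants, over partitions without singletons. So, for $k$ even and $\eta\le v$,
$$\mathbb E\big[(G(w)-v)^k\big]\le(2k^3)^k(\eta v)^{k/2}.$$

Call $w$ *regular* if $\max_xn_w(x)\le T^{1/20}$. Since $g(x,y)\le C(1+|x-y|)^{2-d}$, the sum of $g(x,\cdot)$ over any $S$ sites is at most $CS^{2/d}$. A regular piece therefore satisfies $H\le CT^{1/20+2/3}$, and hence $\eta/v\le T^{-1/6}$. For such a piece, Markov's inequality with $k=2\lfloor T^{1/100}\rfloor$ bounds the integrand in $\Delta$ by
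$$v\big(2k^3T^{1/20-1/12}\big)^k\le ve^{-k}.$$

For the other pieces, the integrand is at most $2v$. By transience, they form a fraction at most $Se^{-cT^{1/20}}$ of $\Gamma$. Hence $\Delta\le n^de^{-T^c}$ for $T$ large.

**Step 4. Conclusion.** Take first $T_1=T$. The pieces of level at most $v_+$ form a Poisson process of intensity $v_+\mu_T$, and $Tv_+\le u+T^{-1/25}$. With probability at least $1-\Delta$, their occupation time is at least $L_u$ on $B_n$.

Take next $T_1=T+2S$. The cores of the pieces of level at most $v_-$ form a Poisson process of intensity $v_-\mu_T$, and $Tv_-\ge u-T^{-1/25}$. With probability at least $1-\Delta$, their occupation time is at most $L_u$ on $B_n$.

The open set is a monotone function of the occupation times, so these two couplings prove the proposition for both signs of $t$. ∎

## 4. Proof of Theorem 1.3

Here $\pi_n(t)=\mathbb P[0\leftrightarrow\partial B_n\text{ in }\{\Psi\le t\}]$, and constants may depend on $F$. Since $\pi_n(t')\to0$, it is enough to check the hypothesis of Lemma A.1 with $\zeta=1/(8d)$. So let $\varepsilon\le1/2$, $\pi_m(t)\le\varepsilon$ and $n\ge m/\varepsilon$.

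We use a decomposition as in [DGRS23]. Let $Q$ be the kernel of the lazy simple random walk. For a function $f$ on edges, let $Df(x)=(4d)^{-1/2}\sum_{e\ni x}f(e)$, so that $DD^*=Q$. As $g=\frac12\sum_{k\ge0}Q^k$, we can write
$$\varphi=2^{-1/2}\sum_{k\ge0}Q^k(W_k+DW_k'),$$
where $W_k$ and $W_k'$ are independent vector-valued white noises on sites and on edges.

Let $\ell=\lceil\varepsilon^{-1/(2d)}\rceil$. Group all the noises with $k\ge\ell$ into a single variable, indexed by $\infty$. Its contribution to each value of $\varphi$ has standard deviation at most $C\ell^{-1/4}$. Group the other noises according to the cubes of a tiling of side $\ell$. The contribution of a cube has bounded variance and is supported within distance $\ell+1$ of the cube.

Let $\tau$ be the minimum, over paths in $B_n$ from $0$ to $\partial B_n$, of the maximum of $\Psi$ along the path. Then $\pi_n(s)=\mathbb P[\tau\le s]$. Moreover, $\tau$ is a function of finitely many values $\varphi_y$, and it is $C$-Lipschitz for the supremum norm. These values have a joint density, so a.s. $\tau$ is differentiable at $\varphi$ and $\sum_y|\partial_y\tau|\le C$.

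Let $\chi$ be smooth and non-decreasing, with $\chi'$ compactly supported. Let $\psi$ be the contribution of the variable $i$ and let $\psi'$ be an independent copy. Let $\tau'$ be the value of $\tau$ when $\psi$ is replaced by $\psi'$. As in [Pis86], interpolate along $\psi\cos\theta+\psi'\sin\theta$, $0\le\theta\le\pi/2$. At each $\theta$, the derivative of this field is an independent copy of it. Hence
$$\int\chi'(s)\,\mathrm{Inf}_i(1_{\tau\le s})\,ds=\mathbb E|\chi(\tau)-\chi(\tau')|\le\frac\pi2\sum_y\mathrm{Var}[\psi_y]^{1/2}\,\mathbb E\big[\chi'(\tau)|\partial_y\tau|\big].$$
Each $y$ is affected by a bounded number of cubes. Since $\chi$ is arbitrary, we get for almost every $s$
$$\mathrm{Inf}_\infty(1_{\tau\le s})\le C\ell^{-1/4}\pi_n'(s),\qquad\sum_{i\ne\infty}\mathrm{Inf}_i(1_{\tau\le s})\le C\pi_n'(s).$$

To determine $1_{\tau\le s}$, read the variable $\infty$, choose $j$ uniformly in $\{1,\dots,n\}$, and explore the clusters of $\partial B_j$. A cube is read only if a site within distance $C\ell$ of it lies on $\partial B_j$ or is connected to $\partial B_j$. For $s\le t$, this has probability at most $C\ell^d(m/n+\pi_m(s))\le C\varepsilon^{1/2}$. By Theorem 1.5, for almost every $s\le t$,
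$$\tfrac12\pi_n(s)\le C\big(\ell^{-1/4}+\varepsilon^{1/2}\big)\pi_n'(s)\le C\varepsilon^{1/(8d)}\pi_n'(s).$$
The increments of the monotone function $\log\pi_n$ are at least the integrals of its derivative. So $\pi_n(t-\eta)\le\exp(-c\eta\varepsilon^{-1/(8d)})$ for all $\eta>0$, as required. ∎

## Appendix A. An iteration lemma

The following is a variant of the classical iteration of Menshikov [Men86].

**Lemma A.1.** *Let $c,\zeta>0$ and $t_1<t_2$. There exist $\varepsilon_0,c'>0$, depending only on these numbers, with the following property. Let $a_n(t)\in[0,1]$ be non-increasing in $n\ge n_0$ and non-decreasing in $t\in[t_1,t_2]$. Assume that, for all $0<\varepsilon\le1/2$, $m\ge n_0$, $n\ge m/\varepsilon$ and $t_1\le t-\eta<t\le t_2$,*
$$a_m(t)\le\varepsilon\ \Longrightarrow\ a_n(t-\eta)\le\exp(-c\eta\varepsilon^{-\zeta}).$$
*If $a_{n_0}(t_2)\le\varepsilon_0$, then $a_n(t_1)\le\exp(-c'(n/n_0)^{\zeta/8})$ for all $n\ge2n_0/\varepsilon_0$.*

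*Proof.* Let $\varepsilon_j=\varepsilon_0^{2^j}$, $n_{j+1}=\lceil n_j/\varepsilon_j\rceil$ and $\eta_j=c^{-1}\varepsilon_j^\zeta\log(1/\varepsilon_{j+1})$. Choose $\varepsilon_0\le1/2$ so that $\sum_j\eta_j\le(t_2-t_1)/2$. By induction, $a_{n_j}(t_2-\sum_{i<j}\eta_i)\le\varepsilon_j$ and $n_j\le n_0\varepsilon_j^{-2}$.

One more application of the assumption, with $\eta=(t_2-t_1)/2$, gives $a_{n_{j+1}}(t_1)\le\exp(-c'\varepsilon_j^{-\zeta})$. If $n_{j+1}\le n<n_{j+2}$, then $n/n_0\le\varepsilon_j^{-8}$, and the claim follows. ∎

## References

[Bou99] Bourgain, J. *On sharp thresholds of monotone properties.* Appendix to Friedgut, E., *Sharp thresholds of graph properties, and the k-SAT problem.* J. Amer. Math. Soc. 12, 1999.

[BT17] Benjamini, I. and Tassion, V. *Homogenization via sprinkling.* Ann. Inst. H. Poincaré Probab. Statist. 53, 2017.

[Cer15] Cerf, R. *A lower bound on the two-arms exponent for critical percolation on the lattice.* Ann. Probab. 43, 2015.

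[CMT24] Contreras, D., Martineau, S. and Tassion, V. *Supercritical percolation on graphs of polynomial growth.* Duke Math. J. 173, 2024.

[DGRS23] Duminil-Copin, H., Goswami, S., Rodriguez, P.-F. and Severo, F. *Equality of critical parameters for percolation of Gaussian free field level sets.* Duke Math. J. 172, 2023.

[DGRST23a] Duminil-Copin, H., Goswami, S., Rodriguez, P.-F., Severo, F. and Teixeira, A. *Phase transition for the vacant set of random walk and random interlacements.* arXiv preprint, 2023.

[DGRST23b] Same authors. *Finite range interlacements and couplings.* arXiv preprint, 2023.

[DGRST23c] Same authors. *A characterization of strong percolation via disconnection.* arXiv preprint, 2023.

[DRT19] Duminil-Copin, H., Raoufi, A. and Tassion, V. *Exponential decay of connection probabilities for subcritical Voronoi percolation in $\mathbb R^d$.* Probab. Theory Related Fields 173, 2019.

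[GV20] Garban, C. and Vanneuville, H. *Bargmann-Fock percolation is noise sensitive.* Electron. J. Probab. 25, 2020.

[LP17] Last, G. and Penrose, M. *Lectures on the Poisson Process.* Cambridge University Press, 2017.

[LSS97] Liggett, T. M., Schonmann, R. H. and Stacey, A. M. *Domination by product measures.* Ann. Probab. 25, 1997.

[Men86] Menshikov, M. V. *Coincidence of critical points in percolation problems.* Soviet Math. Dokl. 33, 1986.

[MOS13] Mossel, E., Oleszkiewicz, K. and Sen, A. *On reverse hypercontractivity.* Geom. Funct. Anal. 23, 2013.

[Mui24] Muirhead, S. *Percolation of strongly correlated Gaussian fields II. Sharpness of the phase transition.* Ann. Probab. 52, 2024. arXiv:2206.10724.

[OD14] O'Donnell, R. *Analysis of Boolean Functions.* Cambridge University Press, 2014.

[OSSS05] O'Donnell, R., Saks, M., Schramm, O. and Servedio, R. *Every decision tree has an influential variable.* Proc. 46th IEEE FOCS, 2005.

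[Pis86] Pisier, G. *Probabilistic methods in the geometry of Banach spaces.* Lecture Notes in Math. 1206, Springer, 1986.

[PT15] Popov, S. and Teixeira, A. *Soft local times and decoupling of random interlacements.* J. Eur. Math. Soc. 17, 2015.

[Rod14] Rodriguez, P.-F. *Level set percolation for random interlacements and the Gaussian free field.* Stochastic Process. Appl. 124, 2014. arXiv:1302.7024.

[Szn10] Sznitman, A.-S. *Vacant set of random interlacements and percolation.* Ann. of Math. 171, 2010.
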